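\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sl}{\mathrm{Sl}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Omin}{\overline{O}_{\min}}
\newcommand{\Proof}{\noindent\textit{Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Th}[Prop]{Theorem}
\newtheorem{Lemma}[Prop]{Lemma}

\begin{document}

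\title{On an irreducible symplectic sixfold with symmetry group $U_4(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a six-dimensional irreducible symplectic variety whose symplectic automorphisms form the simple group $U_4(3)$ of order $3\,265\,920$. It has second Betti number $3$, a simply connected nonsingular locus and $540$ singular points, each of them modelled on the minimal nilpotent orbit closure of type $G_2$. The variety is a cover of degree $81$ of a moduli space of complexes on a K3 surface for a nongeneral stability condition.
\end{abstract}

\section{Introduction}

Can a moduli space for a nongeneral stability condition on a K3 surface lead to a new irreducible symplectic variety? Can such a variety have symmetries that are not visible on the surface or on its Mukai lattice?

If one only resolves the moduli space, nothing new is to be expected. The moduli spaces of sheaves admitting a symplectic resolution were determined in \cite{KLS} for general ample divisors, and Zowislok \cite{Zow} excluded new irreducible symplectic manifolds for many nongeneral ones. For a primitive Mukai vector, perturbing the stability condition always gives a deformation of a Hilbert scheme of points \cite{BM}.

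We pass to a finite cover instead. On a sufficiently deep intersection of walls the stable locus is no longer simply connected, and its covers extend to symplectic varieties with different singularities. For one such intersection, built from the ternary Golay code, both questions have a positive answer. Our main result collects theorems \ref{Cover}, \ref{Group} and \ref{Betti}:\\

{\noindent\bf Theorem.\ \it
There is a projective irreducible symplectic variety $Y$ of dimension six with the following properties.
\begin{enumerate}
\item $Y$ has exactly $540$ singular points, and at each of them it is analytically isomorphic to the closure of the minimal nilpotent orbit of $\mathfrak g_2$. It is terminal and locally factorial, and its nonsingular locus is simply connected.
\item The group of symplectic automorphisms of $Y$ is the simple group $U_4(3)=\mathrm{PSU}_4(\F_9)$. It permutes the singular points transitively with stabiliser $U_3(3)$.
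\item One has $b_2(Y)=3$, and $U_4(3)$ is also the group of automorphisms acting trivially on $H^2(Y,\Z)$.
\item The quotient of $Y$ by a subgroup $(\Z/3)^4\subset U_4(3)$ is a moduli space of semistable complexes on a K3 surface $S$. It has a projective symplectic resolution, which is birational to $\Hilb^3(S)$.
\end{enumerate}
}

\noindent The variety $Y$ is singular and has no symplectic resolution that is projective, so the problem of finding a new irreducible symplectic \emph{manifold} is not solved here. On the other hand, neither $Y$ nor its group is accounted for by the manifolds we know:\\

{\noindent\bf Corollary \ref{New}.\ \it
No projective deformation of $Y$ is birational to the quotient of a projective symplectic manifold by a finite group of symplectic automorphisms. The group $U_4(3)$ has no nontrivial birational action on a manifold of $K3^{[n]}$, generalised Kummer or OG6 type.\\
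}

\noindent Moreover, the Riemann--Roch polynomial of $Y$ is $\frac12(x+1)(x+2)(x+4)$, where $x$ is a multiple of the Beauville--Bogomolov form, see proposition \ref{RR}. For the known manifolds the roots are equally spaced.

Let us compare this with earlier work. Singular irreducible symplectic varieties have been obtained as moduli spaces \cite{PR}, as terminalisations of quotients \cite{Fuj,Men,BGMM,Car} and as compactified Lagrangian fibrations \cite{LLX}. The fourfolds with $b_2=3$ in \cite{FM} are quasi-\'etale quotients, and fourfolds with $b_2=4$ and simply connected nonsingular locus appear in \cite{Men,DKPW,Maz}. Since Mukai's work \cite{Muk}, finite symplectic groups have been studied through their action on the second cohomology, see e.g.\ \cite{HM,MM}. The kernel of this action is solvable for all known manifolds \cite{Bea1,BNS,MW}; for the singular setting see \cite{DO}. In our example the whole simple group lies in the kernel.

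Reversing a Kummer construction by means of a code goes back to Nikulin \cite{Nik} and, for cusps, to Barth \cite{Bar}. The closest predecessor of our construction is the hyper-Kummer construction of Floccari and Fu \cite{Flo,FF}, who recover sixfolds of generalised Kummer type as $(\Z/2)^5$-covers of contractions of sixfolds of $K3^{[3]}$ type. The local model of our cover is due to Brylinski and Kostant \cite{BK}.

The proof runs as follows. In sections \ref{SecM} and \ref{SecY} we construct a moduli space $M$ with $A_2$-singularities along ten fourfolds, and its cover $Y$. The Torelli theorem provides a group $(\Z/3)^4.A_6$ of automorphisms of $Y$. In section \ref{SecH} we find further ones: an intermediate cover is birational to the quotient of an abelian sixfold by the reflection group $G(3,3,3)$, and this group is normalised by the Hessian group. In section \ref{SecG} the $G_2$-singularities bound the size of the group generated by all these automorphisms. Its subgroups of order three that are conjugate to an inertia group then turn out to form a generalised quadrangle with $280$ points and $112$ lines. This is the well-known configuration on the Fermat quartic surface over $\F_9$, and it identifies the group.

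\section{Notation and conventions}

We work over $\C$. Names of finite groups, their character degrees and their maximal subgroups are taken from \cite{ATLAS}.

\subsection{Symplectic varieties}\label{SecSV}

Symplectic varieties are understood in the sense of \cite{Bea2}. A finite surjective morphism of normal varieties is quasi-\'etale if it is \'etale in codimension one. A projective symplectic variety $Y$ is irreducible symplectic if on every quasi-\'etale cover the algebra of reflexive forms is generated by the symplectic form. We use the following results.
\begin{enumerate}
\item A symplectic variety is terminal if and only if its singular locus has codimension at least four \cite{Na1}. If it is moreover projective and $\Q$-factorial then all its deformations are locally trivial \cite{Na2}.
\item Every projective symplectic variety has a quasi-\'etale cover that is a product of an abelian variety and irreducible symplectic varieties \cite{HP}. An irreducible symplectic variety is simply connected, see \cite{GGK} section 13.
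\item If $Y$ is irreducible symplectic of dimension six then $H^2(Y,\R)$ carries a form $q$ of signature $(3,b_2-3)$, and $\int x^6$ is a positive multiple of $q(x)^3$ \cite{BL}. It is a formal consequence of this relation that for $q(h)>0$ the pairing
\begin{equation}\label{Pairing}
(x,y)\mapsto\int xyh^2
\end{equation}
is nondegenerate on the symmetric square $S^2H^2(Y,\R)$.
\end{enumerate}

\subsection{Moduli spaces and walls}\label{SecMW}

Let $S$ be a projective K3 surface and $\Lambda(S)=\Z\oplus\NS(S)\oplus\Z$ the algebraic part of its Mukai lattice. We write $x.y$ for the Mukai pairing and fix $v=(1,0,-2)$, so $v^2=4$.

For every irreducible symplectic manifold $\tilde M$ birational to $\Hilb^3(S)$ one has $H^2(\tilde M,\Z)=v^\perp$, and the birational automorphisms act faithfully on this lattice \cite{Bea1}. The subspace $S^2H^2\subset H^4$ has codimension $299-276=23$, and by \cite{EGL} a line bundle $\mL$ satisfies
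\begin{equation}\label{RRHilb}
\chi(\tilde M,\mL)=\binom{q(\mL)/2+4}{3}\,.
\end{equation}

A class $a\in\Lambda(S)\cap v^\perp$ is called a root if $a^2=-2$, or if $a^2=-4$ and $a.v^\perp\subset2\Z$. The closure of the movable cone is a fundamental chamber for the group generated by the reflections in the roots. The simple roots correspond to the prime exceptional divisors, and a simple root of square $-2$ is the class of its divisor. A Hodge isometry of the Mukai lattice that fixes $v$ and preserves the movable cone is induced by a birational automorphism. For these facts see \cite{Mar} sections 6 and 9 and \cite{BM} theorem 5.7.

Now let $h\in\Lambda(S)\cap v^\perp$ be a class with $h^2>0$ in the closure of the movable cone. Let $\omega\in\Lambda(S)_\R$ satisfy $\omega^2>0$, $\omega.v>0$ and $\omega.h=0$, and assume that no $(-2)$-class of $\Lambda(S)$ is orthogonal to both $h$ and $\omega$. By \cite{Bri} theorem 1.1 there is a stability condition $\tau$ in the distinguished component with central charge $x\mapsto(\pm h+i\omega).x$ for one choice of the sign. We denote the reduced moduli space of $\tau$-semistable objects of class $v$ by $M_\tau(v)$, see \cite{AHH}. It has the following properties.
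\begin{enumerate}
\item For general $\tau'$ near $\tau$ the manifold $\tilde M=M_{\tau'}(v)$ is a birational model of $\Hilb^3(S)$ on which $h$ is nef, and the natural morphism $\tilde M\to M_\tau(v)$ contracts exactly the curves of $h$-degree zero. The two identifications of $H^2(\tilde M,\Z)$ with $v^\perp$, by the birational map and by Mukai's homomorphism, differ by reflections in roots orthogonal to $h$. See \cite{BM} theorems 1.1, 1.2 and 10.2.
\item Every $(-2)$-class of $\Lambda(S)$ is the class of a $\tau$-semistable object. If this object is stable then it is the only semistable object of its class and phase. See \cite{BM} sections 2 and 6.
\item At a polystable object $\bigoplus F_j^{\oplus n_j}$ the space $M_\tau(v)$ is analytically isomorphic to the affine quiver variety of the Ext-quiver of the $F_j$ with dimension vector $(n_j)$, see \cite{AS,Dav}.
\end{enumerate}

\subsection{The minimal singularity of type $G_2$}\label{SecG2}

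Let $\Omin\subset\mathfrak g_2$ be the closure of the minimal nilpotent orbit. It is the six-dimensional cone over the adjoint variety of $G_2$, whose Picard group is generated by the hyperplane class. Hence the link of its vertex is simply connected with $H^2=0$, and the singularity is analytically factorial and not a quotient singularity. The linear automorphisms of the cone form the group $G_2(\C)\times\C^*$.

Let $\mN\subset\mathfrak{sl}_3$ be the nilpotent cone. Its nonsingular locus has fundamental group $\Z/3$. By \cite{BK} the corresponding triple cover of $\mN$ is $\Omin$, and the covering group is the centre of $\Sl_3(\C)\subset G_2(\C)$. We say that a subgroup of $G_2(\C)$ is of central type if it is conjugate to this centre. Its generators have trace $-2$ in the seven-dimensional representation.

\begin{Lemma}\label{Max28}
Let $F\subset G_2(\C)$ be a finite group with more than ten subgroups of central type. Then $F$ has at most $28$ of them, and $F$ is one of the groups $L_2(8)$, $U_3(3)$ and $U_3(3){:}2$.
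\end{Lemma}
\Proof
By Cohen and Wales \cite{CW} a finite subgroup of $G_2(\C)$ is conjugate into $\Sl_3(\C).2$, into the central product $\Sl_2(\C)\circ\Sl_2(\C)$ or into the monomial group $2^3\cdot L_3(2)$, or else it is irreducible on $\C^7$ and one of
$$L_2(7),\quad \mathrm{PGl}_2(7),\quad L_2(13),\quad L_2(8),\quad U_3(3),\quad U_3(3){:}2\,.$$
In $\Sl_3(\C).2$ the elements of order three and trace $-2$ lie in the centre of $\Sl_3(\C)$. For the central product one has $\C^7=(\C^2\otimes\C^2)\oplus S^2\C^2$, so they lie in the factor acting on $S^2\C^2$, and a finite subgroup of $\Sl_2(\C)$ has at most ten subgroups of order three. In the monomial group and in the first three groups of the list every element of order three has trace $1$. The group $L_2(8)$ has only $28$ subgroups of order three. In the last two groups the elements in question form the class 3A, which has $56$ elements.
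\qed

\section{A moduli space with ten singular strata}\label{SecM}

Let $\mG\subset\F_3^{12}$ be the extended ternary Golay code, see \cite{CS} chapters 3 and 10. It is self-dual with minimal weight six. Let $\mC\subset\F_3^{10}$ be the code of those words that vanish in the last two coordinates. It has dimension four and contains $60$ words of weight six and $20$ words of weight nine. Its dual $\mC^\perp$ arises from $\mG$ by deleting two coordinates, so it has minimal weight four. The monomial automorphisms of $\mG$ that fix the last two basis vectors form a group $A_6\subset2.M_{12}$, which permutes the other ten coordinates faithfully and transitively.

For $1\le i\le10$ let $R_i$ be a negative definite lattice of type $A_2$ with simple roots $r_{i1},r_{i2}$, and identify $R_i^\vee/R_i$ with $\F_3$. Let $L\supset\bigoplus R_i$ be the even overlattice defined by $\mC$. It has discriminant $9$, and all its $(-2)$-vectors lie in the $R_i$. The last two coordinates of $\mG$ identify $L^\vee/L=\mC^\perp/\mC$ with $\F_3^2$, and the discriminant form becomes $\frac23(a^2+b^2)$.

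\begin{Lemma}\label{Lattice}
There are an abelian surface $A$ with a symplectic group automorphism $\zeta$ of order three and a class $h$ with the following properties, where $S$ denotes the minimal resolution of $\bar S:=A/\langle\zeta\rangle$.
\begin{enumerate}
\item $h$ lies in the closure of the movable cone of $\Hilb^3(S)$, and $h^2>0$.
\item $S$ has Picard number $20$, and $\Lambda(S)\cap h^\perp=\Z v\oplus L$.
\item The $r_{ik}$ with $i\le9$ are the classes of the exceptional curves of $S\to\bar S$.
\end{enumerate}
\end{Lemma}
\Proof
Let $N:=A_2\oplus A_2$ be positive definite. The map $(a,b)\mapsto(a+b,a-b)$ is an anti-isometry between the discriminant forms of $L$ and $N$, so these lattices are mutually orthogonal complements in an even unimodular lattice of signature $(4,20)$. Choose vectors $\alpha,\beta$ of square two in the first summand of $N$ with $\alpha.\beta=-1$, and a vector $\alpha'$ of square two in the second one. Set
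$$v:=\alpha+\alpha',\qquad w:=\beta+r_{10,1},\qquad h:=v+4\beta\,.$$
Then $v^2=4$, $w^2=0$, $v.w=-1$, $h.v=0$ and $h^2=28$. Thus $v$ and $w$ span a hyperbolic plane. Its complement is a K3 lattice, which contains $R_1,\dots,R_9$ and the positive definite rank two lattice $T:=N\cap v^\perp\cap h^\perp$. Let $S$ be a K3 surface with transcendental lattice $T$. We identify the unimodular lattice with the Mukai lattice of $S$ such that $v=(1,0,-2)$ and $w=(0,0,1)$.

Let $K\subset L$ be the saturation of $R_1\oplus\dots\oplus R_9$ and $H\in\NS(S)\cap K^\perp$ a general class of positive square. After changing the marking by a sign and by reflections, $H$ is nef and the $r_{ik}$ with $i\le9$ are the classes of the curves contracted by $H$. By Barth's theorem on K3 surfaces with nine cusps \cite{Bar}, the contraction has the form $A/\langle\zeta\rangle$. This gives item 3.

Replacing $h$ by $-h$ if necessary, $h$ and $H$ both lie in the positive cone $C$ of the subspace $K^\perp\subset\NS(\Hilb^3(S))_\R$. We claim that a root $a$ whose wall meets $C$ lies in $K$ or in $K^\perp$. Write $a=a'+a''$ with $a'\in K^\vee$ and $a''\perp K$. As $a''$ is orthogonal to a class in $C$, it is zero or has negative square. The lattice $K^\vee$ is defined by the code obtained from $\mG$ by deleting three coordinates. This code has minimal weight three, so all nonzero vectors of $K^\vee$ have square at most $-2$. If $a^2=-2$ this forces $a'=0$ or $a''=0$. If $a^2=-4$ then $a'\in2K^\vee$, hence $a'=0$.

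As $H$ is nef, the closure of the movable cone therefore meets $C$ in a fundamental chamber for the reflections in the roots of $K^\perp$. We apply a suitable product of these reflections to both $h$ and $L$. This achieves item 1 and does not move $K$. By construction $\Lambda(S)\cap h^\perp\cap v^\perp=L$, and $\Z v\oplus L$ is saturated because the discriminants $4$ and $9$ of its primitive summands are coprime.
\qed

\noindent We keep these data for the rest of the article. Since $L$ has odd discriminant it contains no roots of square $-4$. After changing the basis of $R_{10}$ by its Weyl group, the simple roots orthogonal to $h$ are therefore the twenty classes $r_{ik}$. We denote the corresponding prime divisors by $E_{ik}$ on every birational model of $\Hilb^3(S)$. For $i\le9$ they parametrise the subschemes meeting an exceptional curve.

Set $\rho_i:=r_{i1}+r_{i2}$ and $\omega:=v-\epsilon\sum\rho_i$ for small $\epsilon>0$. A class $u=av+x\in\Z v\oplus L$ with $u^2\ge-2$ satisfies $|x^2|\le4a^2+2$. Hence $\omega.u$ has the sign of $a$ whenever $a\neq0$, and $\omega.r_{ik}=\epsilon$. In particular, section \ref{SecMW} applies and yields a stability condition $\tau$ and a morphism
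$$\pi:\tilde M\to M:=M_\tau(v)\,.$$

\begin{Prop}\label{Strata}
$M$ is a projective symplectic variety with $b_2(M)=3$, and $\pi$ is a symplectic resolution with exceptional locus $\bigcup E_{ik}$. The singular locus of $M$ is the union of the ten fourfolds $Z_i:=\pi(E_{i1})=\pi(E_{i2})$.
\begin{enumerate}
\item Each $Z_i$ contains exactly two special points. They lie on no other $Z_j$, and there $M$ is analytically isomorphic to $\mN$.
\item If $p\in M$ is not special and $I=\{i\mid p\in Z_i\}$ then $|I|\le3$, and at $p$ the variety $M$ is analytically isomorphic to $\C^{6-2|I|}\times\prod_{i\in I}\C^2/(\Z/3)$.
\end{enumerate}
\end{Prop}
\Proof
The class $u$ of a stable summand of a polystable object in $M$ lies in $\Z v\oplus L$ and satisfies $u^2\ge-2$ and $\omega.u>0$. By the choice of $\omega$ there is exactly one summand $F$ whose class is not in $L$, it has multiplicity one, and the other classes are positive roots. For the same reason the semistable objects $F_{ik}$ of class $r_{ik}$ are stable. Nonisomorphic stable objects of the same phase have nonnegative Mukai pairing. As $\rho_i.r_{i1}=-1$, every summand other than $F$ is one of the $F_{ik}$, and
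$$v(F)=v-\sum_i\lambda_i\quad\text{with}\quad\lambda_i\in R_i,\quad\lambda_i.r_{ik}\le0,\quad\sum_i|\lambda_i^2|\le6\,.$$
The possible values of $\lambda_i$ are $0$, $\rho_i$, $2r_{i1}+r_{i2}$ and $r_{i1}+2r_{i2}$, with squares $0$, $-2$, $-6$ and $-6$.

If some $\lambda_i$ has square $-6$ then the others vanish and $F$ is rigid. We call such a point special. Each of these twenty classes $v(F)$ occurs exactly once: a semistable object of this class exists, and by the above list it cannot decompose further. The Ext-quiver is the quiver $A_2$ with dimension vector $(2,1)$ and framing $(3,0)$, whose quiver variety is $\mN$.

Otherwise $\lambda_i=\rho_i$ for $i$ in a set $I$ with at most three elements, and $\lambda_i=0$ for $i\notin I$. The Ext-quiver consists of loops at $F$ and of one triangle $F,F_{i1},F_{i2}$ for each $i\in I$, and all dimensions are one. This gives the model in item 2.

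All these models are normal and $\Q$-factorial, and the stable objects form their nonsingular loci. Hence $\pi$ is surjective and birational, $M$ is the ample model of $h$, and the exceptional locus is the union of the prime exceptional divisors orthogonal to $h$. At a general point of the locus $\lambda_i\neq0$ the classes of all stable factors lie in $\Z v\oplus R_i$. So the curves over such a point have degree zero on $R_i^\perp$, and the divisors over this locus are $E_{i1}$ and $E_{i2}$. Finally, $H^2(M,\Q)$ consists of the classes that vanish on all contracted curves, so it is the complement of $L$ in $v^\perp$.
\qed

\section{The cover}\label{SecY}

As $\tilde M$ is simply connected, the characters of $\pi_1(M_\reg)$ of order dividing three correspond to the combinations of the $E_{ik}$ that are divisible by three in $H^2(\tilde M,\Z)$. Thus
$$H^1(M_\reg,\Z/3)=L/\textstyle\bigoplus R_i=\mC\,.$$
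Let $f:Y\to M$ be the associated quasi-\'etale Galois cover. Its group is $Q:=\mathrm{Hom}(\mC,\F_3)\cong(\Z/3)^4$. The inertia group along $Z_i$ is the subgroup $Q_i$ generated by the $i$-th coordinate function. We denote the pullbacks of the symplectic form and of the ample class to $Y$ by $\sigma$ and $h$.

\begin{Th}\label{Cover}
$Y$ is an irreducible symplectic variety with exactly $540$ singular points, at each of which it is analytically isomorphic to $\Omin$. It is terminal and locally factorial, and $Y_\reg$ is simply connected.

The stabiliser in $Q$ of a singular point is one of the $Q_i$, and each $Q_i$ fixes exactly $54$ singular points.
\end{Th}
\Proof
As $\mC^\perp$ has minimal weight four, any three of the $Q_i$ are independent. At a point that is not special, the local fundamental group $(\Z/3)^I$ therefore injects into $Q$, and $Y$ is nonsingular over this point. At a special point of $Z_i$ the local fundamental group is $\Z/3$ and its image contains $Q_i$. So there are $27$ points over it, each with stabiliser $Q_i$, and by section \ref{SecG2} the cover is locally $\Omin\to\mN$. This gives $20\cdot27=540$ singular points, which are terminal and factorial.

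The local fundamental groups of $Y$ are trivial, so every quasi-\'etale cover of $Y$ is \'etale and has a finite nonempty singular locus. Such a variety is neither a nontrivial product nor an abelian variety. By the decomposition theorem some cover of $Y$ is irreducible symplectic, and hence so is $Y$. In particular, $\pi_1(Y_\reg)=\pi_1(Y)$ is trivial.
\qed

\begin{Prop}\label{RR}
Let $\mL$ be a line bundle on $M$ and $x:=\frac32q(\pi^*\mL)$. Then
$$\chi(Y,f^*\mL)=\tfrac12(x+1)(x+2)(x+4)\,.$$
\end{Prop}
\Proof
The structure sheaf of the normalisation of $\tilde M$ in $\C(Y)$ is a sum of line bundles $\mL_c$ on $\tilde M$, indexed by $c\in\mC$, and $f_*\mO_Y=\bigoplus\pi_*\mL_c$. The class of $\mL_c$ is a sum with one term $-\frac13(r_{i1}+2r_{i2})$ or $-\frac13(2r_{i1}+r_{i2})$ for each $i$ in the support of $c$. Thus $q(\mL_c)$ is $-4$ for a word of weight six and $-6$ for a word of weight nine.

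In the local models of proposition \ref{Strata} the cone of contracted curves is generated by the general fibres of the exceptional divisors. Hence $\mL_c$ is $\pi$-nef and has no higher direct images. With $t:=x/3$, equation (\ref{RRHilb}) yields
$$\chi(Y,f^*\mL)=\binom{t+4}3+60\binom{t+2}3+20\binom{t+1}3=\frac{(3t+1)(3t+2)(3t+4)}2\,.$$
\qed

\noindent Let $G$ be the group of automorphisms of $Y$ that preserve $\sigma$ and $h$. It is a linear algebraic group, and it is finite because $Y$ is not uniruled. The Torelli theorem describes the part of $G$ that is visible on $M$:

\begin{Lemma}\label{Normaliser}
The normaliser of $Q$ in $G$ satisfies $N_G(Q)/Q\cong A_6$, and this group permutes $Q_1,\dots,Q_{10}$ faithfully and transitively.
\end{Lemma}
\Proof
Every automorphism of $M$ lifts to $Y$, so $N_G(Q)/Q$ is the group of symplectic birational automorphisms of $\tilde M$ that fix $h$. Such a map permutes the $r_{ik}$ and is the identity on the complement of $L$ in $v^\perp$, which is spanned over $\Q$ by $h$ and the transcendental lattice. As the discriminant of $v^\perp$ is prime to three, the map acts trivially on $L^\vee/L$. It therefore defines a monomial automorphism of $\mC$ that is trivial on $\mC^\perp/\mC$, i.e.\ an element of the group $A_6$ of section \ref{SecM}, and it is determined by this element.

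Conversely, an element of $A_6$ acts on $L$ by permuting the $r_{ik}$, a sign change acting as the exchange of $r_{i1}$ and $r_{i2}$. It extends by the identity on $L^\perp$ to a Hodge isometry of the Mukai lattice. This isometry fixes $v$ and $h$ and permutes the simple roots orthogonal to $h$, so it preserves the movable cone and is induced by a birational automorphism.
\qed

\section{Automorphisms from the Hessian group}\label{SecH}

In this section we construct elements of $G$ that do not normalise $Q$. They come from a second description of $Y/Q_{10}$.

We regard $A$ as a module over the Eisenstein integers $\Z[\zeta]$ and set $\theta:=\zeta-\zeta^2$. Then $A[\theta]\cong\F_3^2$ is the fixed locus of $\zeta$. In $\Z[\zeta]^3$ with its standard hermitian form consider the lattice
$$B:=\{x\mid x_1+x_2+x_3\equiv0\bmod\theta\}\,.$$
It is generated by its vectors $u$ of norm two. The reflections $x\mapsto x-(x,u)u$ generate the group $\Phi=G(3,3,3)$ of monomial matrices whose nonzero entries are powers of $\zeta$ with product one. The dual lattice satisfies
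$$B^\vee/B=\F_3e\oplus\F_3e'\quad\text{with}\quad e:=(1,0,0),\quad e':=(1,1,1)/\theta\,.$$
The group $\Phi$ is exactly the kernel of the action of the unitary group of $B$ on $B^\vee/B$. Indeed, an element of the kernel preserves $\Z[\zeta]^3$ and is therefore monomial, and fixing $e$ and $e'$ modulo $B$ amounts to the two conditions on the entries. The two reflections of order three
$$s(x):=(\zeta x_1,x_2,x_3),\qquad s'(x):=x+\frac{\zeta-1}3(x_1+x_2+x_3)\cdot(1,1,1)$$
belong to the classical Hessian group. They preserve $B$ and act on $B^\vee/B$ as nontrivial transvections fixing $e$ and $e'$, respectively. Hence $\langle\Phi,s,s'\rangle/\Phi=\Sl_2(\F_3)$.

Now consider the abelian sixfold
$$A_B:=A\otimes_{\Z[\zeta]}B=\{(a_1,a_2,a_3,b)\in A^4\mid a_1+a_2+a_3=\theta b\}$$
and its quotient $W_0:=A_B/\Phi$. The kernel of the isogeny $A_B\to A\otimes_{\Z[\zeta]}B^\vee$ is $\Theta=A[\theta]\otimes_{\F_3}B^\vee/B$, and $\Phi$ fixes it pointwise. Letting $\Theta$ act by translations we get a faithful action of
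$$\Gamma:=\Theta\rtimes\Sl_2(\F_3)$$
on $W_0$. The subgroup $\Gamma_0:=(A[\theta]\otimes e)\times\langle s\rangle$ is elementary abelian of order $27$. As $A[\theta]\otimes e$ is the kernel of $A_B\to A^3$, one has
$$W_0/\Gamma_0=A^3/\langle\Phi,s\rangle=S^3\bar S\,.$$

\begin{Lemma}\label{WLemma}
Let $W$ be the fibre product of $W_0$ and $\Hilb^3(\bar S_\reg)$ over $S^3\bar S$.
\begin{enumerate}
\item $W\to\Hilb^3(\bar S_\reg)$ is \'etale, and $W$ is connected and simply connected.
\item $\Gamma$ acts on $W$ by birational maps that are isomorphisms in codimension one. They preserve the symplectic form and act trivially on $\Pic(W)_\Q$.
\end{enumerate}
\end{Lemma}
\Proof
\begin{enumerate}
\item If no coordinate of a point of $A^3$ is fixed by $\zeta$ then its stabiliser in $\langle\Phi,s\rangle$ is conjugate to a group of permutation matrices. These lie in $\Phi$ and fix the coordinate $b$. Hence $W_0\to S^3\bar S$ is \'etale over $S^3\bar S_\reg$, and $W$ is a connected \'etale cover.

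The elements of $\Phi$ with fixed locus of codimension two in $A_B$ are the reflections. They are all conjugate, and the fixed locus $\{a_1=a_2\}\cong A^2$ is connected. Up to subsets of codimension two, $W$ is therefore obtained from $W_0$ by resolving a single family of $A_1$-singularities, with one exceptional divisor $\Delta$. It follows that $\pi_1(W)$ is the quotient of $H_1(A_B,\Z)\rtimes\Phi$ by the normal subgroup generated by the reflections. This subgroup contains $\Phi$, and it contains $H_1(A,\Z)\otimes u$ for every $u$ of norm two because $(B,u)=\Z[\zeta]$. So it is the whole group.

\item The first claim follows from the description of $W$ just given, and $\Gamma$ preserves $\Delta$. If $V$ is the reflection representation of $\Phi$ then $H^1(A_B,\C)\cong V^{\oplus2}\oplus\bar V^{\oplus2}$. As $V$ is irreducible and $\Phi$ contains the scalar $\zeta$, one has $H^1(W_0,\C)=0$, and $H^2(W_0,\C)$ is spanned by four copies of the hermitian form. Thus $\Gamma$ acts trivially on $H^2(W_0,\C)$. In particular, it fixes the symplectic form and all of $\Pic(W)_\Q=\Pic(W_0)_\Q\oplus\Q\Delta$.\qed
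\end{enumerate}

\begin{Prop}\label{Parabolic}
There is a subgroup $P\subset G$ that contains $Q$ and centralises $Q_{10}$, together with an isomorphism $P/Q_{10}\cong\Gamma$. It maps $Q/Q_{10}$ to $\Gamma_0$, and $Q_1,\dots,Q_9$ to the nine subgroups of order three of $\Gamma_0$ that are not contained in $\Theta$.
\end{Prop}
\Proof
The variety $\Hilb^3(\bar S_\reg)$ is the complement of the $E_{ik}$ with $i\le9$. Its maximal elementary abelian $3$-cover belongs to the words of $\mC$ vanishing in the tenth coordinate, so it has degree $27$ and equals $W$. Hence
$$\C(W)=\C(Y/Q_{10})\quad\text{and}\quad\Gamma_0=Q/Q_{10}\,.$$
The images of $Q_1,\dots,Q_9$ in $\Gamma_0$ are distinct. They are not contained in $\Theta$ because the triple cover $A^3/\Phi\to S^3\bar S$ has nontrivial inertia along the cycles through any given singular point of $\bar S$.

Let $D_1,D_2\subset W$ be the preimages of $E_{10,1}$ and $E_{10,2}$. Their complement is isomorphic in codimension one to the projective variety $Y/Q_{10}$, so it has only constant regular functions. Therefore $D_k$ is the only effective divisor in its class in $\Pic(W)_\Q$. By lemma \ref{WLemma} every $\gamma\in\Gamma$ preserves $D_1$, $D_2$ and $h$. Thus $\gamma$ acts on $Y/Q_{10}$ as an isomorphism in codimension one that preserves an ample class, i.e.\ as an automorphism.

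It remains to lift $\gamma$. One has $\C(Y)=\C(W)(\sqrt[3]{\varphi})$ for a function $\varphi$ whose divisor on $W$ is congruent to $D_1+2D_2$ modulo three. So the divisor of $\gamma^*\varphi/\varphi$ is divisible by three. As $W$ is simply connected, $\Pic(W)$ has no torsion, and $\gamma^*\varphi/\varphi$ is a cube. Hence $\gamma$ lifts to $\C(Y)$, and its lifts commute with $Q_{10}$. They are automorphisms of the normalisation $Y$ of $Y/Q_{10}$ in this field, and they preserve $\sigma$ and $h$. Let $P$ be the group of all lifts.
\qed

\noindent Let $\mD$ be the set of subgroups of $G$ that are conjugate to $Q_1$. By lemma \ref{Normaliser} it contains $\mB:=\{Q_1,\dots,Q_{10}\}$. All that we need from the proposition is the following.

\begin{Cor}\label{Blocks}
For each $j$ there is a set $\mD_j\subset\mD\setminus\{Q_j\}$ of $36$ subgroups commuting with $Q_j$ with the following properties.
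\begin{enumerate}
\item $\mD_j$ is divided into four blocks of nine, and two of its members commute if and only if they lie in the same block. One block is $\mB\setminus\{Q_j\}$, and each block together with $Q_j$ is conjugate to $\mB$.
\item Two members of different blocks generate a group that has $\Sl_2(\F_3)$ as a quotient.
\item An element of $Q$ that normalises all members of $\mD_j$ lies in $Q_j$.
\item A singular point that is not fixed by $Q_j$ is fixed by exactly one member of each block.
\end{enumerate}
\end{Cor}
\Proof
By lemma \ref{Normaliser} we can assume $j=10$. The commutator of $s$ with $t\otimes e'\in\Theta$ is $\pm t\otimes e$. Hence the images of $Q_1,\dots,Q_9$ are conjugate under $\Theta$, and the normaliser of $\Gamma_0$ is the preimage of the normaliser of $\langle s\rangle\subset\Sl_2(\F_3)$. So these images have $36$ conjugates in $\Gamma$, nine over each of the four Sylow $3$-subgroups of $\Sl_2(\F_3)$.

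Let $\mD_{10}$ be the set of $P$-conjugates of $Q_1$. A conjugate whose image lies in $\Gamma_0$ is contained in $Q$ and fixes a singular point, so it is one of the $Q_i$ by theorem \ref{Cover}. Therefore $\mD_{10}$ maps bijectively to the $36$ subgroups of $\Gamma$. Items 1 and 2 follow because any two Sylow $3$-subgroups generate $\Sl_2(\F_3)$. An element of $\Gamma_0\setminus\Theta$ permutes three of the blocks cyclically, and a nonzero element $t\otimes e$ moves the subgroup $\langle s'\rangle$. This proves item 3.

Finally, let $O$ be a $P$-orbit of singular points that are not fixed by $Q_{10}$. Each point of $O$ is fixed by exactly one member of the block $\{Q_1,\dots,Q_9\}$ by theorem \ref{Cover}. As $P$ preserves $O$ and permutes the blocks transitively, the same holds for every block.
\qed

\section{The automorphism group}\label{SecG}

By item 1 of corollary \ref{Blocks} a member of $\mD_j\setminus\mB$ commutes with $Q_j$ and with no other member of $\mB$. So the ten sets $\mD_j\setminus\mB$ are disjoint, and we know $10+10\cdot27=280$ members of $\mD$. The singularities of $Y$ leave no room for more:

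\begin{Prop}\label{Count}
$\mD$ is the union of $\mB$ and the sets $\mD_j$. Every singular point of $Y$ is fixed by exactly $28$ members of $\mD$, and they generate a group $U_3(3)$.
\end{Prop}
\Proof
Let $y$ be a singular point and $Q_i$ its stabiliser in $Q$. For each of the nine indices $j\neq i$ it is fixed by three members of $\mD_j\setminus\mB$. Thus at least $28$ members of $\mD$ fix $y$. Let $F$ be the group generated by all members that fix $y$.

The finite group $F$ acts faithfully on the Zariski tangent space at $y$ and preserves the tangent cone $\Omin$, so $F\subset G_2(\C)\times\C^*$. At every singular point it fixes, $Q_1$ acts as the covering group of $\Omin\to\mN$. By conjugation, every member of $\mD$ that fixes $y$ is a subgroup of $G_2(\C)$ of central type. Lemma \ref{Max28} now shows that there are exactly $28$ of them. The group $L_2(8)$ has abelian Sylow $2$-subgroups and is excluded by item 2 of corollary \ref{Blocks}. As $F$ is generated by elements of order three, it is $U_3(3)$.

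Every member of $\mD$ fixes exactly $54$ singular points. Counting the incident pairs in two ways gives
$$54\cdot|\mD|=540\cdot28\,,$$
hence $|\mD|=280$.
\qed

\noindent Recall that a generalised quadrangle of order $(s,t)$ is a system of points and lines with $s+1$ points on each line and $t+1$ lines through each point, such that two points lie on at most one line and a point outside a line is collinear with exactly one of its points. Up to isomorphism there is only one generalised quadrangle of order $(9,3)$, see \cite{PT} section 6.2 for the dual statement. It consists of the $\F_9$-rational points and lines of the hermitian surface in $\mathbb P^3$. Its automorphism group $\mathrm{P\Gamma U}_4(3)$ contains $U_4(3)$ as a normal subgroup of index eight.

\begin{Th}\label{Group}
One has $G\cong U_4(3)$. This group acts transitively on the singular points of $Y$ with stabiliser $U_3(3)$.
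\end{Th}
\Proof
We call the members of $\mD$ points and the conjugates of $\mB$ lines. A line consists of ten pairwise commuting points. By proposition \ref{Count} the points different from $Q_j$ that commute with $Q_j$ are exactly those of $\mD_j$. Hence the lines through $Q_j$ are given by the four blocks. In particular, two distinct points are collinear if and only if they commute, and then they lie on only one line. Moreover, a point outside $\mB$ commutes with exactly one point of $\mB$. As $G$ is transitive on points and on lines, we have a generalised quadrangle of order $(9,3)$.

It has $280\cdot4/10=112$ lines. The stabiliser of the line $\mB$ is $N_G(Q)$, so by lemma \ref{Normaliser}
$$|G|=112\cdot81\cdot360=3\,265\,920=|U_4(3)|\,.$$
An element that acts trivially on $\mD$ lies in $Q$ by lemma \ref{Normaliser}, and then in every $Q_j$ by item 3 of corollary \ref{Blocks}. So it is the identity, and $G$ is a subgroup of index eight of $\mathrm{P\Gamma U}_4(3)$. The simple group $U_4(3)$ has no proper subgroup of index at most eight, hence $G=U_4(3)$.

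The stabiliser of a singular point is a proper subgroup because it does not contain $Q$, and it contains $U_3(3)$ by proposition \ref{Count}. The only maximal subgroups of $U_4(3)$ whose order is divisible by $|U_3(3)|=6048$ are the groups $U_3(3)$, and they have index $540$.
\qed

\noindent The size of the group in turn controls the second cohomology.

\begin{Th}\label{Betti}
One has $b_2(Y)=3$. The group $G$ is the group of all symplectic automorphisms of $Y$, and it is the kernel of the action of $\mathrm{Aut}(Y)$ on $H^2(Y,\Z)$.
\end{Th}
\Proof
We use real coefficients. The space $H^2(Y)^Q=H^2(M)$ is spanned by $h$ and the real and imaginary parts of $\sigma$, so $G$ fixes it. Its orthogonal complement $U$ is a real representation of $G$ with $U^Q=0$, and we have to show that $U=0$.

First we bound the image $V$ of $H^4(M)$ in $H^4(\tilde M)$. The general fibres of $E_{ik}\to Z_i$ represent the linear form $q(r_{ik},\cdot)$. For $\gamma\in V$ the class $\gamma h^2$ has top degree on $Z_i$, so there are numbers $c_i(\gamma)$ with
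$$\int_{\tilde M}\gamma\,h^2ab=c_i(\gamma)\,q(a,b)\quad\text{for all }a\in R_i,\ b\in H^2(\tilde M)\,.$$
Thus $V$ is orthogonal, for the pairing (\ref{Pairing}), to all products $R_i\cdot R_i^\perp$ and to the kernel of $q$ on each $S^2R_i$. These span a subspace of $S^2H^2(\tilde M)$ of codimension $6+10=16$. Hence $V\cap S^2H^2(\tilde M)$ has dimension at most $16$, and $\dim V\le16+23=39$.

The pairing (\ref{Pairing}) is nondegenerate on $S^2H^2(Y)$, and therefore on its $Q$-invariant part. On this part it factors through $H^4(Y)^Q=H^4(M)$ and can be computed in $V$. So
$$6+\dim(S^2U)^Q=\dim(S^2H^2(Y))^Q\le39\,.$$
The $Q$-module $U$ is a sum of irreducible planes, and each of them contributes an invariant to $S^2U$. It follows that $\dim U\le66$.

The irreducible representations of $U_4(3)$ of degree less than $90$ have degrees $1$, $21$, $35$ and $35$, and all of them are real. A real representation of $Q$ of odd dimension has a nonzero invariant vector. Hence $U=0$.

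In particular, $Y$ has Picard number one and every automorphism fixes $h$. As $Y$ is simply connected, $H^2(Y,\Z)$ has no torsion, and the remaining claims follow.
\qed

\begin{Cor}\label{New}
No projective deformation of $Y$ is birational to the quotient of a projective symplectic manifold by a finite group of symplectic automorphisms. The group $U_4(3)$ has no nontrivial birational action on a manifold of $K3^{[n]}$, generalised Kummer or OG6 type.
\end{Cor}
\Proof
All deformations of $Y$ are locally trivial. A projective deformation $Y'$ therefore has the same singularities as $Y$, and it has $b_2=3$ and Picard number one. Let $Y''$ be a projective symplectic variety birational to $Y'$. A $\Q$-factorial terminalisation of $Y''$ is isomorphic to $Y'$ in codimension one, so it has Picard number one as well. Hence it coincides with both $Y'$ and $Y''$. Since $\Omin$ is not a quotient singularity, $Y''$ is not a quotient of a manifold.

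A birational action of the nonabelian simple group $U_4(3)$ on an irreducible symplectic manifold fixes the symplectic form and a positive $(1,1)$-class. For the listed types the complement of the resulting three-space in $H^2$ has dimension at most $20$, so the action on $H^2$ is trivial. But the groups acting trivially on $H^2$ are solvable for these types \cite{Bea1,BNS,MW}.
\qed

\end{document}
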